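\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[The Poincar\'e problem for rational maps]
{Dynamical degrees and the Poincar\'e problem for rational maps}
\author{Claude}
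\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Poincar\'e problem for cohomologically hyperbolic rational
self-maps of $\PP^d$, in every dimension. The degrees of totally invariant
hypersurfaces and of invariant foliations are bounded in terms of $d$, the
degree of the map, and the gap between its dynamical degrees. We also show that
the degree of a rational solution of a linear difference system over such a map
is at most linear in the degree of the system. It follows that the summation
problem is decidable, that all Darboux polynomials can be computed, and that so
can the linear relations among Mahler functions of several variables attached
to a hyperbolic matrix.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon\PP^d\dashrightarrow\PP^d$ be a dominant rational map over an
algebraically closed field $k$ of characteristic zero. It acts on
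$K=k(x_1,\dots,x_d)$ by $\sigma(y)=y\circ f$. Fix a non-zero polynomial $Q$ with
irreducible factors $Q_1,\dots,Q_s$. A non-zero polynomial $P$ is a
\emph{Darboux polynomial relative to $Q$} if
\begin{equation}\label{eq:darboux}
\sigma(P)=c\,Q_1^{n_1}\cdots Q_s^{n_s}\,P
\qquad\text{for some } c\in k^{*},\ n_1,\dots,n_s\in\Z .
\end{equation}
Such polynomials are the standard tool for finding first integrals and invariant
measures of $f$, with $Q$ built from the denominators and the Jacobian of $f$
\cite{FV93,CEM19}. Their geometric counterparts are the \emph{totally invariant
hypersurfaces}. These are the reduced hypersurfaces $V$ that equal the union of
all irreducible hypersurfaces mapped dominantly by $f$ to a component of $V$.

Looking for these objects in a given degree is a finite task. The difficulty is
to know at which degree to stop.

\begin{problem}[Poincar\'e problem for rational maps]\label{prob:poincare}
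Bound the degrees of the irreducible factors of Darboux polynomials, of the
totally invariant hypersurfaces, and of the invariant foliations of $f$.
\end{problem}

For invariant curves of plane vector fields this is Poincar\'e's question
\cite{Po91}. There, a bound in terms of the degree holds under a hypothesis on
the singularities \cite{Car94} and fails in general \cite{LN02}. For maps without
a non-constant invariant rational function, the number of totally invariant
hypersurfaces is finite \cite{Can10,BMT22}, but these theorems do not bound their
degree. The degree is at most $d+1$ when $f$ is a non-invertible morphism
\cite{FS94}. In dimension two, invariant curves of birational maps and invariant
foliations have been described using the geometry of surfaces
\cite{DJS07,CF03,FP11}. We know of no general bound for birational maps in
dimension three or more.

Our hypothesis concerns dynamical degrees. Let $f$ be a dominant rational
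self-map of a normal projective variety $X$ of dimension $d\geq1$, and let $L$ be
an ample divisor on $X$. Put
\[
\delta_i(f)=\frac{\bigl((f^{*}L)^i\cdot L^{d-i}\bigr)}{(L^d)},\qquad
\lambda_i(f)=\lim_{n\to\infty}\delta_i(f^n)^{1/n}\qquad(0\leq i\leq d),
\]
where the intersection number is taken on the graph of $f$. The limits exist by
\cite{DS05,Da20,Tr20}. Set
\[
\mu_i(f)=\frac{\lambda_i(f)}{\lambda_{i-1}(f)},\qquad
\gap(f)=\min_{1\leq i\leq d}|\log\mu_i(f)| .
\]
The map is \emph{cohomologically hyperbolic} if $\gap(f)>0$. Equivalently, one of
its dynamical degrees exceeds all the others. Our first theorem solves
Problem~\ref{prob:poincare} for all such maps.

\begin{theorem}\label{main:poincare}
For all $d,e\geq1$ and $\gamma>0$ there is a constant $C=C(d,e,\gamma)$ with the
following property. Let $f\colon\PP^d\dashrightarrow\PP^d$ be a dominant rational
map of degree at most $e$ with $\gap(f)\geq\gamma$.
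\begin{enumerate}
\item For every $Q\neq0$, the irreducible polynomials dividing some Darboux
polynomial relative to $Q$ are finite in number up to scalars. The sum of their
degrees is at most $C(1+\deg Q)$.
\item Every totally invariant hypersurface has degree at most $C$. If $f$ is
birational, the sum of the degrees of all periodic irreducible hypersurfaces is
at most $C$.
\item Every distribution, and in particular every foliation, that is invariant
under some iterate of $f$ has degree at most $C$.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant does not depend on the coefficients of $f$, on the exponents in
\eqref{eq:darboux}, or on the periods. Nothing is assumed about the singularities
of $f$. Cohomologically hyperbolic maps include the birational maps of $\PP^2$
with $\lambda_1>1$, those of $\PP^3$ with $\lambda_1\neq\lambda_2$, and the
monomial maps whose matrix has no eigenvalue of modulus one \cite{FW12,Li12}.
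Without hyperbolicity there is no bound in terms of degrees
(Remark~\ref{rmk:sharp}). We do not treat the question of bounds that depend on
the coefficients in that case.
\end{remark}

The proof passes through linear difference equations, where the corresponding
question is a basic one in symbolic computation.

\begin{problem}[Summation problem, cf.\ {\cite[Section 2]{CFKL24}}]
Given $b\in K$, decide whether $\sigma(y)-y=b$ has a solution $y\in K$. More
generally, find the rational solutions of a system $\sigma(y)=Ay+b$.
\end{problem}

Algorithms exist for towers of sums and products \cite{Ka81,ABPS21} and for
Mahler equations in one variable \cite{CDDM18}. There are partial results when
$\sigma$ comes from a linear recurrence \cite{CFKL24,DW24}. These methods depend
on the special shape of $\sigma$, and they do not apply to a general non-linear
recurrence. Define the degree of a tuple of rational functions as the least $m$
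such that the tuple can be written over a common denominator using polynomials
of degree at most $m$.

\begin{theorem}\label{main:linear}
Let $f\colon\PP^d\dashrightarrow\PP^d$ be cohomologically hyperbolic. There is a
constant $C_f$ such that, for all $r\geq1$, $A\in\GL_r(K)$ and $b\in K^r$, every
solution $y\in K^r$ of $\sigma(y)=Ay+b$ satisfies
\[
\deg y\leq C_f\,(r+1)\deg(A,b).
\]
If $k$ is computable, for instance $k=\overline{\Q}$, then $C_f$ can be computed
from $f$, and there are algorithms to do the following.
\begin{enumerate}
\item Given $A$ and $b_1,\dots,b_s\in K^r$, compute a basis of the space of
$(c,y)\in k^s\times K^r$ with $\sigma(y)=Ay+\sum_jc_jb_j$.
\item Decide whether the system $\sigma(y)=Ay$ is reducible, and whether $f$ has
an invariant foliation of a given codimension.
\item Determine all Darboux polynomials relative to a given $Q$, and all totally
invariant hypersurfaces.
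\end{enumerate}
\end{theorem}

The algorithms do not need the value of $\gap(f)$. The degree bound behind both
theorems holds on every normal projective variety (Theorem~\ref{thm:subspace}).
It also has the following consequence.

\begin{corollary}\label{main:mahler}
Let $k$ be computable and let $f\colon\PP^d\dashrightarrow\PP^d$ be
cohomologically hyperbolic. Suppose that $f$ is regular at the origin of $\A^d$,
fixes it, and has nilpotent differential there. Let $A\in\GL_r(K)$, and let
$y\in k[[x_1,\dots,x_d]]^r$ be a solution of $\sigma(y)=Ay$, given by an algorithm
for its coefficients. Then one can compute all $K$-linear relations among
$y_1,\dots,y_r$, and decide which of these series are rational.
\end{corollary}

For $f(x)=x^q$ this is known \cite{BC17,AF18}. The corollary extends it to Mahler
functions of several variables attached to a hyperbolic matrix, such as those
for $f(x_1,x_2)=(x_1x_2,x_1)$.

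\medskip
\noindent{\bf Idea of the proof.}
As in Darboux's method for vector fields, we replace $P$ by $dP/P$. This turns
\eqref{eq:darboux} into a linear difference system whose degree does not depend on
the exponents $n_j$. A solution $y$ of such a system is a rational map to a
projective space, so it defines a nef class $D$ on a birational model of $X$. The
equation says that $f^{*}D-D$ is bounded independently of $y$.

If all $\mu_i>1$, then $(f^n)^{*}$ expands the degree of every nef class for large
$n$, and the bound follows at once. This fails when some $\mu_i<1$, as happens
for every hyperbolic birational map. We prove instead that, up to a factor
subexponential in $n$,
\[
\deg_LD\ \lesssim\ \max_i\ \min\bigl\{\mu_i^{\,n}\deg_{(f^n)^{*}L}D,\ \
\mu_i^{-n}\deg_L(f^n)^{*}D\bigr\}
\]
for every nef $D$. If $D$ is large and almost invariant, the three degrees are
nearly equal. This forces some $\mu_i$ to be $1$.

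This inequality is a counterpart for divisors of Xie's recursive inequalities
\cite{Xi24}, which control degrees of curves and heights of points. We obtain it
by comparing mixed intersection numbers one factor at a time, using Siu's
inequality and the Ptolemy inequality. The latter was applied to degree growth
by Hu and Jiang \cite{HJ26} and by Hu \cite{Hu26}. The uniformity in
Theorem~\ref{main:poincare} comes from Xie's semicontinuity theorem \cite{Xi24}.

\medskip
\noindent{\bf Convention.}
\begin{itemize}
\item The field $k$ is algebraically closed of characteristic zero.
\item A \emph{model} of $X$ is a normal projective variety with a birational
morphism to $X$. A \emph{class} is a numerical class of $\R$-Cartier divisors on a
model, identified with its pull-backs to higher models. We write $D\leq D'$ if
$D'-D$ is pseudo-effective. Such an inequality may be intersected with $d-1$ nef
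classes.
\item A dominant rational map $g\colon X\dashrightarrow X$ pulls back classes,
through models on which it becomes a morphism. The operator $g^{*}$ preserves
nefness, bigness and the order $\leq$. It multiplies intersection numbers by
$\lambda_d(g)$, and $(g^n)^{*}=(g^{*})^n$.
\item For a nef and big class $M$ we set $\deg_MD=(D\cdot M^{d-1})/(M^d)$. Thus
$\deg_{g^{*}M}g^{*}D=\deg_MD$.
\item The valuation attached to a prime divisor or an irreducible polynomial $E$
is denoted by $v_E$.
\end{itemize}

\section{A three-term inequality for nef classes}

This section establishes the inequality on which everything else rests. Fix a
normal projective variety $X$ of dimension $d\geq1$ and an ample divisor $L$. For
a dominant rational map $g\colon X\dashrightarrow X$, put
\[
\nu_i(g)=\frac{\delta_i(g)}{\delta_{i-1}(g)},\qquad
R(g)=\max_{0\leq i\leq d}\frac{\delta_i(g)^2}{\delta_i(g^2)},\qquad
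c_d=d\,2^{d^2+2d}.
\]
Taking $i=0$ shows that $R(g)\geq1$.

\begin{proposition}\label{prop:threeterm}
Every nef class $D$ satisfies
\[
\deg_LD\leq c_d\,R(g)\max_{1\leq i\leq d}
\min\Bigl\{\nu_i(g)\deg_{g^{*}L}D,\ \ \nu_i(g)^{-1}\deg_Lg^{*}D\Bigr\}.
\]
\end{proposition}

We need two known inequalities. Siu's inequality \cite[Theorem 2.2.15]{La04} says
that, for nef classes $M$ and $D$, the difference $M-D$ is big as soon as
$(M^d)>d\,(M^{d-1}\cdot D)$. Consequently
\begin{equation}\label{eq:siu}
D\leq d\,(\deg_MD)\,M\qquad\text{for $D$ nef and $M$ nef and big.}
\end{equation}
The second is the Ptolemy inequality. We recall its short proof from
\cite[Section 2]{Hu26}.

\begin{lemma}\label{lem:ptolemy}
Let $d\geq2$, let $\Gamma$ be a product of $d-2$ nef classes, and let
$D_1,\dots,D_4$ be nef. Then the numbers $p_{ij}=(D_i\cdot D_j\cdot\Gamma)$ satisfy
\[
p_{12}p_{34}\leq2\,(p_{13}p_{24}+p_{14}p_{23}).
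\]
\end{lemma}

\begin{proof}
Work on a model carrying all the classes. By the Hodge index theorem, and by
approximating nef classes with ample ones, the matrix $(p_{ij})$ has at most one
positive eigenvalue. This stays true when its diagonal entries, which are
non-negative, are replaced by $0$. The new matrix has trace zero, so its
determinant is at most $0$. This determinant equals
\[
-(x+y+z)(-x+y+z)(x-y+z)(x+y-z),
\]
where $x,y,z$ are the non-negative square roots of $p_{12}p_{34}$, $p_{13}p_{24}$,
$p_{14}p_{23}$. It would be positive if $x>y+z$. Hence
$x^2\leq(y+z)^2\leq2(y^2+z^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:threeterm}]
Set $M_-=L$, $M_0=g^{*}L$, $M_+=(g^2)^{*}L$ and $N=g^{*}D$. For integers
$a,b\geq0$ define
\begin{align*}
m(a,b)&=\bigl(M_+^a\cdot M_-^b\cdot M_0^{d-a-b}\bigr)&&(a+b\leq d),\\
u(a,b)&=\bigl(N\cdot M_+^a\cdot M_-^b\cdot M_0^{d-1-a-b}\bigr)/m(a,b)
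&&(a+b\leq d-1),\\
\rho(a,b)&=\frac{m(a+1,b)\,m(a,b+1)}{m(a,b)\,m(a+1,b+1)}&&(a+b\leq d-2).
\end{align*}
The numbers $m(a,b)$ are positive, because $M_-,M_0,M_+$ are nef and big. We have
$u(0,0)=\deg_LD$, and
\begin{equation}\label{eq:sides}
\frac{m(i,0)}{(L^d)}=\lambda_d(g)\,\delta_i(g),\qquad
\frac{m(0,d-i)}{(L^d)}=\delta_i(g),\qquad
\frac{m(i,d-i)}{(L^d)}=\delta_i(g^2).
\end{equation}

For $a+b\leq d-2$, apply Lemma~\ref{lem:ptolemy} to
$(D_1,\dots,D_4)=(N,M_0,M_+,M_-)$ and $\Gamma=M_+^aM_-^bM_0^{d-2-a-b}$. Dividing
by $m(a,b)\,m(a+1,b+1)$ gives
\begin{equation}\label{eq:step}
u(a,b)\leq4\rho(a,b)\max\{u(a+1,b),\,u(a,b+1)\}.
\end{equation}
The same computation applies with $M_0$ in place of $N$. In that case $u$ is
identically $1$, so
\begin{equation}\label{eq:rholower}
4\rho(a,b)\geq1 .
\end{equation}
For $1\leq j\leq d-1$, the product of the $\rho(a,b)$ over the rectangle
$0\leq a<j$, $0\leq b<d-j$ telescopes. By \eqref{eq:sides},
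\begin{equation}\label{eq:rectangle}
\prod_{a<j,\ b<d-j}\rho(a,b)=\frac{m(j,0)\,m(0,d-j)}{m(0,0)\,m(j,d-j)}
=\frac{\delta_j(g)^2}{\delta_j(g^2)}\leq R(g).
\end{equation}

We claim that, for some $i\in\{1,\dots,d\}$,
\begin{equation}\label{eq:walk}
u(0,0)\leq2^{d^2}R(g)\,u(i-1,d-i).
\end{equation}
This is clear if $d=1$. If $d\geq2$, start at $(0,0)$ and apply \eqref{eq:step}
$d-1$ times, moving each time to the neighbour where $u$ is larger. The walk ends
at a point $(i-1,d-i)$. Write its penultimate point as $(j-1,d-j-1)$. All points
of the walk except the last lie in the rectangle of \eqref{eq:rectangle}, which
has at most $d^2/4$ points. By \eqref{eq:rholower}, the product of the factors
$4\rho$ along the walk is at most their product over the whole rectangle. The
latter is at most $2^{d^2}R(g)$, which proves \eqref{eq:walk}.

It remains to estimate $u(i-1,d-i)$. Its numerator is
$(N\cdot M_+^{i-1}\cdot M_-^{d-i})$. Applying \eqref{eq:siu} to $N$, first with
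$M_+$ and then with $M_-$, we find
\[
u(i-1,d-i)\leq d\,\min\Bigl\{
\frac{m(i,d-i)}{m(i-1,d-i)}\deg_{M_+}N,\ \
\frac{m(i-1,d-i+1)}{m(i-1,d-i)}\deg_{M_-}N\Bigr\}.
\]
By \eqref{eq:sides} and \eqref{eq:rholower},
\begin{align*}
\frac{m(i,d-i)}{m(i-1,d-i)}
&=\frac{m(i,0)}{m(i-1,0)}\prod_{0\leq b<d-i}\rho(i-1,b)^{-1}
\leq4^d\,\nu_i(g),\\
\frac{m(i-1,d-i+1)}{m(i-1,d-i)}
&=\frac{m(0,d-i+1)}{m(0,d-i)}\prod_{0\leq a<i-1}\rho(a,d-i)^{-1}
\leq4^d\,\nu_i(g)^{-1}.
\end{align*}
Finally, $\deg_{M_+}N=\deg_{g^{*}L}D$ and $\deg_{M_-}N=\deg_Lg^{*}D$. Together
with \eqref{eq:walk}, this gives the proposition.
\end{proof}

\section{Almost invariant nef classes have bounded degree}

We now deduce the degree bound, first for classes and then for solutions of
difference equations. We keep $X$ and $L$, and we fix a dominant rational map
$f\colon X\dashrightarrow X$.

\begin{definition}
Let $\theta>0$. An integer $n\geq1$ is \emph{$\theta$-separating} for $f$ if
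\[
\max\Bigl\{\frac{\nu_i(f^n)}{\theta^n},\ \frac{\theta^n}{\nu_i(f^n)}\Bigr\}
\geq2c_d\,R(f^n)\qquad\text{for } i=1,\dots,d .
\]
For such an $n$ we put
\[
B(f,\theta,n)=d\,\max\bigl\{\theta^{-n},\,\nu_d(f^n)^{-1}\bigr\}
\sum_{l=0}^{n-1}\theta^{\,n-1-l}\,\delta_1(f^l).
\]
\end{definition}

The condition involves only the degrees of $f^n$ and $f^{2n}$. As $n\to\infty$ we
have $\nu_i(f^n)^{1/n}\to\mu_i(f)$ and $R(f^n)^{1/n}\to1$. So if $\theta$ differs
from all the $\mu_i(f)$, then every large $n$ is $\theta$-separating.

\begin{theorem}\label{thm:classes}
Let $n$ be $\theta$-separating for $f$, and let $a\geq0$. Let $(D_j)_{j\in\Z}$ be
a periodic sequence of nef classes such that
\[
-aL\leq f^{*}D_j-\theta D_{j+1}\leq aL\qquad\text{for all } j .
\]
Then $\deg_LD_j\leq a\,B(f,\theta,n)$ for all $j$.
\end{theorem}

\begin{proof}
Put $g=f^n$ and $\Theta=\theta^n$. We have
\[
g^{*}D_j-\Theta D_{j+n}
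=\sum_{l=0}^{n-1}\theta^{\,n-1-l}(f^l)^{*}
\bigl(f^{*}D_{j+n-1-l}-\theta D_{j+n-l}\bigr),
\]
and $(f^l)^{*}L\leq d\,\delta_1(f^l)L$ by \eqref{eq:siu}. Therefore
\begin{equation}\label{eq:iterated}
-a'L\leq g^{*}D_j-\Theta D_{j+n}\leq a'L,\qquad
a'=a\,d\sum_{l=0}^{n-1}\theta^{\,n-1-l}\delta_1(f^l).
\end{equation}

After shifting the indices, we may assume that $x=\deg_LD_0$ is the largest of
the numbers $\deg_LD_j$. Take $j=0$ in \eqref{eq:iterated} and apply $\deg_L$. Then
take $j=-n$ and apply $\deg_{g^{*}L}$, noting that $\deg_{g^{*}L}L=\nu_d(g)^{-1}$.
This gives
\[
\deg_Lg^{*}D_0\leq\Theta x+a',\qquad
\Theta\deg_{g^{*}L}D_0\leq x+a'\,\nu_d(g)^{-1}.
\]
Write $B=B(f,\theta,n)$. For every $i$ we obtain
\begin{align*}
\min\Bigl\{\nu_i(g)\deg_{g^{*}L}D_0,\ \frac{\deg_Lg^{*}D_0}{\nu_i(g)}\Bigr\}
&\leq\min\Bigl\{\frac{\nu_i(g)}{\Theta},\frac{\Theta}{\nu_i(g)}\Bigr\}(x+aB)\\
&\leq\frac{x+aB}{2c_dR(g)} .
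\end{align*}
Proposition~\ref{prop:threeterm} now gives $x\leq(x+aB)/2$, that is, $x\leq aB$.
\end{proof}

Let $K=k(X)$, and let $\sigma=f^{*}$ act on $K$. A non-zero tuple $y=(y_j)$ of
elements of $K$ defines a rational map from $X$ to a projective space. Let $D_y$
be the pull-back of the hyperplane class, and call $h(y)=\deg_LD_y$ the
\emph{height} of $y$. The class $D_y$ is nef, it does not change when $y$ is
multiplied by an element of $K^{*}$, and $D_{\sigma(y)}=f^{*}D_y$.

On any model where $y$ is a morphism, $D_y$ is represented by the divisor
$-\sum_E\min_jv_E(y_j)\,E$. Comparing coefficients on a common model gives the
following rule. Suppose that the entries of a non-zero tuple $z$ are polynomials
over $k$ in the entries of $y^{(1)},\dots,y^{(t)}$, homogeneous of degree $p_l$ in
$y^{(l)}$ for each $l$. Then
\begin{equation}\label{eq:rule}
D_z\leq p_1D_{y^{(1)}}+\dots+p_tD_{y^{(t)}} .
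\end{equation}

For a matrix $A$, we define $D_A$ and $h(A)$ using the tuple of its entries. For a
$K$-subspace $W\subset K^r$, we define $D_W$ and $h(W)$ using its Pl\"ucker
coordinates, and we write $\sigma(W)$ for the $K$-span of the vectors $\sigma(w)$
with $w\in W$. By \eqref{eq:rule}, for $A,A'\in\GL_r(K)$ we have
$h(AA')\leq h(A)+h(A')$ and $h(A^{-1})\leq(r-1)h(A)$.

\begin{theorem}\label{thm:subspace}
Let $f$ be cohomologically hyperbolic, let $n$ be $1$-separating for $f$, and put
$C_f=d\,B(f,1,n)$. Let $A\in\GL_r(K)$, and let $(W_j)_{j\in\Z}$ be a periodic
sequence of subspaces of $K^r$ with $\sigma(W_j)=AW_{j+1}$. Then
\[
h(W_j)\leq C_f\,r\,h(A)\qquad\text{for all } j .
\]
In particular, this bound holds for every subspace $W$ with $\sigma(W)=AW$.
\end{theorem}

\begin{proof}
Let $W$ be a subspace of dimension $s$. The entries of $\bigwedge^sA$ are the
$s\times s$ minors of $A$. Up to signs and the common factor $\det A$, the entries
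of its inverse are the $(r-s)\times(r-s)$ minors of $A$. So \eqref{eq:rule} gives
\[
-(r-s)D_A\leq D_{AW}-D_W\leq sD_A .
\]
Also $D_A\leq d\,h(A)L$ by \eqref{eq:siu}. Since $f^{*}D_{W_j}=D_{AW_{j+1}}$, we can
apply Theorem~\ref{thm:classes} to the classes $D_{W_j}$, with $\theta=1$ and
$a=r\,d\,h(A)$.
\end{proof}

Other values of $\theta$ give a bound for non-linear equations. Here $f$ need not
be hyperbolic.

\begin{corollary}
Let $\Phi$ be an endomorphism of $\PP^r_K$ given by forms of degree $\theta\geq1$,
where $\theta\notin\{\mu_1(f),\dots,\mu_d(f)\}$. Then the solutions
$y\in\PP^r(K)$ of $\sigma(y)=\Phi(y)$ have bounded height.
\end{corollary}

\begin{proof}
By the Nullstellensatz there are identities $Y_j^p=\sum_lG_{jl}\Phi_l$ for
$0\leq j\leq r$, where the $G_{jl}$ are forms of degree $p-\theta$ over $K$. Let
$D_\Phi$ and $D_G$ be the classes of the tuples of coefficients of the $\Phi_l$ and
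of the $G_{jl}$. By \eqref{eq:rule},
\[
D_{\Phi(y)}\leq\theta D_y+D_\Phi,\qquad
pD_y\leq D_G+(p-\theta)D_y+D_{\Phi(y)} .
\]
Thus every solution satisfies $-D_G\leq f^{*}D_y-\theta D_y\leq D_\Phi$. We
conclude by \eqref{eq:siu} and Theorem~\ref{thm:classes}.
\end{proof}

\section{The Poincar\'e problem for cohomologically hyperbolic maps}
\label{sec:poincare}

The goal of this section is Theorem~\ref{main:poincare}. From now on $X=\PP^d$ and
$L$ is a hyperplane. The height of a tuple of coprime polynomials is then the
maximum of their degrees. In particular, $h(1,y)=\deg y$ for every tuple $y$ of
rational functions.

Let $J$ be the Jacobian matrix of $f$ in the coordinates $x_1,\dots,x_d$. If $f$
has degree at most $e$, then $h(J)\leq\deg J\leq2e$. We identify rational
$1$-forms with vectors in $K^d$, so that $f^{*}$ acts on them by
$y\mapsto J^{T}\sigma(y)$.

\begin{proof}[Proof of Theorem~\ref{main:poincare}]
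By Lemma~\ref{lem:uniform} below, $f$ has a $1$-separating integer $n$ bounded in
terms of $d,e,\gamma$. B\'ezout's theorem gives $1\leq\delta_i(f^l)\leq e^{il}$. So
the constant of Theorem~\ref{thm:subspace} satisfies $C_f\leq d^2n\,e^{nd}$, and it
is also bounded in terms of $d,e,\gamma$.

(1) Let $P$ satisfy \eqref{eq:darboux}. Let $y$ and $b$ be the vectors of the
forms $dP/P$ and $\sum_jn_j\,dQ_j/Q_j$. The logarithmic derivative of
\eqref{eq:darboux} is
\begin{equation}\label{eq:dlog}
J^{T}\sigma(y)=y+b .
\end{equation}
Equivalently,
\[
\sigma\begin{pmatrix}1\\y\end{pmatrix}=A\begin{pmatrix}1\\y\end{pmatrix},\qquad
A=\begin{pmatrix}1&0\\0&J^{T}\end{pmatrix}^{-1}
\begin{pmatrix}1&0\\b&I\end{pmatrix}.
\]
Whatever the exponents $n_j$ are, we have $\deg b\leq\deg Q$. Hence
$h(A)\leq2de+\deg Q$, and Theorem~\ref{thm:subspace} gives
\[
\deg y\leq C_f\,(d+1)(2de+\deg Q).
\]
In characteristic zero, $y$ has a pole along every irreducible factor of $P$. So
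the sum of the degrees of the distinct irreducible factors of $P$ is at most
$\deg y$. Since a product of Darboux polynomials relative to $Q$ is again one,
this proves (1).

(2) Write $f=(F_0:\dots:F_d)$. Let $Q$ be the dehomogenization of the product of
$F_0$ and the Jacobian determinant of $(F_0,\dots,F_d)$. Then $\deg Q\leq(d+2)e$,
and $f$ restricts to an \'etale morphism from $\{Q\neq0\}\subset\A^d$ to $\A^d$.
So for each irreducible polynomial $E\nmid Q$ there is an irreducible polynomial
$E'$, defining the image of $\{E=0\}$, such that $v_E\circ\sigma=v_{E'}$.

Let $\Sigma$ be a finite set of valuations of $K$ such that
\begin{equation}\label{eq:stable}
v_E\in\Sigma\iff v_{E'}\in\Sigma\qquad\text{for all irreducible } E\nmid Q .
\end{equation}
Let $P$ be the product of the irreducible polynomials whose valuations lie in
$\Sigma$. Then $v_E(\sigma(P))=v_{E'}(P)=v_E(P)$ for all $E\nmid Q$. So $P$ is a
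Darboux polynomial relative to $Q$, and its degree is bounded by (1).

Condition \eqref{eq:stable} holds for the set of valuations of the components of
a totally invariant hypersurface. If $f$ is birational, then
$v\mapsto v\circ\sigma$ is a bijection. In that case \eqref{eq:stable} also holds
for the union of the cycles of the valuations of finitely many periodic
irreducible hypersurfaces. The hyperplane at infinity adds at most $1$ to the
degree, so (2) follows.

(3) A distribution of codimension $s$ is an $s$-dimensional subspace
$W\subset K^d$ of rational $1$-forms. Its degree is the degree of its tangency
divisor with a general $s$-plane. It is defined by a polynomial $s$-form with
coefficients of degree at most $h(W)$, so its degree is at most $h(W)$.

Put $W_0=W$ and $W_{j+1}=J^{T}\sigma(W_j)$. If $W$ is invariant under an iterate of
$f$, this sequence is periodic. Theorem~\ref{thm:subspace} with $A=(J^{T})^{-1}$
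gives $h(W)\leq2d^2e\,C_f$.
\end{proof}

\begin{lemma}\label{lem:uniform}
For all $d,e,\gamma$ there is an integer $n_0$ with the following property. Every
dominant rational self-map $f$ of $\PP^d$ of degree at most $e$ with
$\gap(f)\geq\gamma$ has a $1$-separating integer $n\leq n_0$.
\end{lemma}

\begin{proof}
Let $S$ be the $\Q$-scheme of $(d+1)$-tuples of forms of degree $e$ with non-zero
Jacobian determinant. Common factors are allowed, so every map in the statement
is a base change of some $f_s$ with $s\in S$. Degrees are invariant under base
change. By noetherian induction, it suffices to treat a non-empty open subset of
each integral closed subscheme $Z\subset S$. Let $\eta$ be the generic point of
$Z$.

Suppose that $f_\eta$ is cohomologically hyperbolic, and choose a $1$-separating
integer $n$ for it. By spreading out the graphs and using generic flatness, the
numbers $\delta_i(f_s^n)$ and $\delta_i(f_s^{2n})$ are constant on a non-empty open
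subset of $Z$. There $n$ is $1$-separating for $f_s$.

Suppose instead that $\mu_i(f_\eta)=1$ for some $i$. By \cite[Theorem 1.8]{Xi24},
each function $s\mapsto\lambda_j(f_s)$ is lower semicontinuous for the Zariski
topology. So on a non-empty open subset of $Z$ we have
\[
-\gamma<\log\lambda_j(f_s)-\log\lambda_j(f_\eta)\leq0\qquad(j=i-1,\,i).
\]
There $|\log\mu_i(f_s)|<\gamma$, so this open set contains no map with
$\gap(f_s)\geq\gamma$.
\end{proof}

\begin{question}
Can the constant in Theorem~\ref{main:poincare}\,(2) be chosen independently of
$\gamma$?
\end{question}

\section{Algorithms for linear difference equations}

It remains to prove Theorem~\ref{main:linear} and Corollary~\ref{main:mahler}. We
use two standard facts. First, over a computable algebraically closed field, one
can decide a first-order condition on finitely many unknowns and find a solution
when one exists. Second, a subspace of $K^r$ of height at most $H$ has a basis of
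polynomial vectors of degree at most $H$. Indeed, Cramer's rule gives a basis
whose non-zero entries are Pl\"ucker coordinates up to sign.

\begin{proof}[Proof of Theorem~\ref{main:linear}]
For the degree bound, apply Theorem~\ref{thm:subspace} to the matrix
$\left(\begin{smallmatrix}1&0\\b&A\end{smallmatrix}\right)$, whose height is
$\deg(A,b)$, and to the line spanned by $(1,y)$.

The numbers $\delta_i(f^n)$ form the multidegree of the graph of $f^n$, so they
are computable. We test $n=1,2,\dots$ until we find a $1$-separating integer, and
this gives $C_f$.

(1) Theorem~\ref{thm:subspace}, applied to the identity matrix, shows that the
fixed field of $\sigma$ is $k$. Solutions of $\sigma(y)=Ay$ that are independent
over $k$ are therefore independent over $K$, as one sees by applying $\sigma$ to
a shortest relation. So the space of solutions $(c,y)$ has dimension at most
$r+s$. Every solution satisfies
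\[
\deg y\leq C_f\,(r+1)\deg(A,b_1,\dots,b_s).
\]
The existence of a solution outside the span of those already found is thus a
first-order condition on finitely many coefficients. After at most $r+s+1$ such
tests we have a basis.

(2) The system is reducible if there is a subspace $0\neq W\subsetneq K^r$ with
$\sigma(W)=AW$. By Theorem~\ref{thm:subspace}, such a $W$ has a polynomial basis of
known degree. Independence and invariance are first-order conditions on the
coefficients of this basis. For foliations, take $A=(J^{T})^{-1}$ and add the
Frobenius integrability equations.

(3) By (1), we can compute a basis of the space of $(n,y)\in k^s\times K^d$
satisfying \eqref{eq:dlog}. Let $P_1,\dots,P_t$ be the irreducible factors of the
denominators in this basis. If $P$ is a Darboux polynomial, then $dP/P$ occurs in
this space, so $P=c\prod_lP_l^{m_l}$ with $c\in k^{*}$ and $m_l\geq0$. Conversely,
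such a product is a Darboux polynomial exactly when
\[
\sum_lm_l\,v_E\bigl(\sigma(P_l)/P_l\bigr)=0
\qquad\text{for every irreducible } E\nmid Q .
\]
These are finitely many computable linear equations in $m_1,\dots,m_t$.

Finally, take $Q$ as in the proof of Theorem~\ref{main:poincare}\,(2). Every
component of a totally invariant hypersurface is then the hyperplane at infinity
or one of the $\{P_l=0\}$. This leaves finitely many candidates, and each can be
checked directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:mahler}]
Let $W=\{\ell\in K^r\mid\ell^{T}y=0\}$. Applying $\sigma$ to a relation gives
$A^{T}\sigma(W)\subset W$, and equality holds because the dimensions agree.
Theorem~\ref{thm:subspace} therefore gives a computable $H$ with $h(W)\leq H$.

Let $\ord$ be the order of vanishing at the origin, extended to quotients of
power series. The order of a matrix is the minimum of the orders of its entries.
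For $N=1,2,\dots$, compute the finite-dimensional $k$-vector space
\[
V_N=\{\ell\in k[x_1,\dots,x_d]^r\mid\deg\ell\leq H,\ \ord(\ell^{T}y)\geq N\}.
\]
Its $K$-span always contains $W$. The spaces $V_N$ decrease, so for large $N$ they
are constant and span exactly $W$. We need a test that recognizes when this has
happened.

If $V_N=0$, then $W=0$. Otherwise, choose vectors of $V_N$ forming a basis of its
$K$-span, by a rule that depends only on $V_N$. Let $U$ be the matrix with these
vectors as rows. Put $A_d=\sigma^{d-1}(A)\cdots\sigma(A)A$, so that
$\sigma^d(y)=A_dy$. Test whether there is a square matrix $M$ over $K$ with
\[
U=M\,\sigma^d(U)A_d\qquad\text{and}\qquad\ord M>-N .
\]
At most one $M$ satisfies the equation, and it is found by linear algebra. The
test succeeds for large $N$, since $U$ is then a fixed basis of $W$.

Suppose the test succeeds, and put $w=Uy$. Then $w=M\sigma^d(w)$. The differential
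of $f^d$ at the origin is zero, so $\ord\sigma^d(w)\geq2\ord w$. If $w\neq0$, this
gives $\ord w\leq-\ord M<N$, contrary to the definition of $V_N$. Hence $w=0$, and
the rows of $U$ form a basis of $W$.

To decide rationality, apply this procedure to the vector $(1,y)$.
\end{proof}

\begin{remark}\label{rmk:sharp}
Hyperbolicity cannot be dropped from the degree bounds. Let $g$ be any dominant
rational self-map of $\A^{d-1}$, and write points of $\A^d$ as $(x,z)$. Both maps
below have $\mu_i=1$ for some $i$.

For $f(x,z)=(g(x),\zeta z)$, with $\zeta$ a primitive $N$-th root of unity, the
hypersurface $z^N=1$ is a minimal totally invariant hypersurface of degree $N$.
The degree of $f$ does not depend on $N$.

For $f(x,z)=(g(x),z+1)$, the equation
\[
\sigma(y)-y=\frac1{z+N}-\frac1z
\]
has degree $2$ and has the solution $\sum_{j=0}^{N-1}(z+j)^{-1}$. An invariant
function has no pole along any hyperplane $z=c$, since it would then have a pole
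along each of its integer translates. So every solution has degree at least $N$.
\end{remark}

\begin{question}
Does the linear bound of Theorem~\ref{main:linear} hold for a monomial map whose
matrix has eigenvalues of modulus one, none of which is a root of unity?
\end{question}

\end{document}
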